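\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}{Claim}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\zb}{\bar z}

\title{Slabs and Sources for the Traveling Salesman's Paths:\\ the Integrality Ratio is $3/2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Every solution $x$ of the subtour elimination linear program for traveling salesman paths is known to be a layered convex combination of spanning trees. This has been used to show that $1.5273\,x$ dominates a convex combination of $\{s,t\}$-tours. We replace the trees by forests grown from randomly chosen slabs, and lower the factor to $3/2$, which is best possible. This proves the conjecture that the integrality ratio for the metric $s-t$ path TSP is $3/2$. The proof gives a polynomial algorithm.

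\smallskip
\noindent{\footnotesize {\bf keywords}: path traveling salesman problem, integrality ratio, narrow cuts, convex combination, forests, parity correction}
\end{abstract}

\section{Introduction}

Schalekamp, Seb\H{o}, Traub and van Zuylen~\cite{SSTZ}, extending and simplifying work of Gottschalk and Vygen~\cite{GV}, wrote each solution $x$ of the subtour elimination LP for the $s-t$ path TSP as a \emph{layered} convex combination of spanning trees: every cut $C$ with $x(C)<2$ is crossed just once by an initial portion of the trees, of total weight $2-x(C)$. The purpose of this decomposition is to be turned into a convex combination of tours that is dominated by a small multiple of $x$. Seb\H{o} and van Zuylen~\cite{SZ} obtained the factor $3/2+1/34$ in this way. Traub and Vygen~\cite{TVgap} lowered it to $1.5284$, and Zhong~\cite{Zhong} to $1.5273$, the best bound that we know of. A long circuit with $s$ and $t$ opposite to each other shows that no factor below $3/2$ is possible (see~\cite{AKS}), and $3/2$ has been the conjectured answer~\cite{SZ,TVgap,Zhong}.

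In this paper we construct a convex combination with factor $3/2$ (Theorem~\ref{thm:tours}). This integrality ratio was known for graph metrics~\cite{SV,Gao}. For general metrics, the dynamic programs of~\cite{TVdp,Zen,TVZ} compare their output with an optimal tour, and do not bound the integrality ratio.

Our construction takes the place of the layered decomposition; it neither uses nor reproves that theorem. We first add to $x$ a vector $v$ that raises all cuts to value at least two. Then $(x+v)/2$ pays for the parity correction of any forest, as in Wolsey's argument~\cite{Wolsey}, and $x-v/2$ is left to pay for connectivity. Linear programming duality cuts the vertex set into \emph{slabs}. We select some slabs as \emph{sources} and grow one tree from each. The idea of correcting the parity of a forest, with the cost of later reconnection included in the edge costs, is due to Seb\H{o} and van Zuylen~\cite{SZ}. The idea of letting cuts take part in layers, according to their value, comes from~\cite{GV,SSTZ}.

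Section~\ref{sec:slabs} defines slabs and sources, and reduces the main result to one inequality for each cost threshold. Section~\ref{sec:sources} gives the distribution of the sources, and Section~\ref{sec:threshold} proves the inequality. We first fix some notation.

Let $(V,E)$ be a complete graph and $s,t\in V$, $s\neq t$. We write $\delta(K)$ for the set of edges with exactly one endpoint in $K$, $x(F)=\sum_{e\in F}x_e$, $c(x)=\sum_e c_ex_e$, and $x(K,K')$ for the weight of the edges between disjoint sets $K$ and $K'$. A vector $x\in\mathbb{R}^E_{\ge0}$ is \emph{feasible} if, for $\emptyset\ne K\subsetneq V$, we have $x(\delta(K))\ge1$ when $K$ separates $s$ from $t$, and $x(\delta(K))\ge2$ otherwise. Every solution of the subtour elimination LP is feasible; its degree constraints will not be needed. An \emph{$\{s,t\}$-tour} is a connected spanning multigraph whose vertices of odd degree are exactly $s$ and $t$. For metric costs it can be shortcut to a Hamiltonian $s-t$ path that is no more expensive.

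\section{Slabs, Sources and Tours}\label{sec:slabs}

\begin{theorem}\label{thm:tours}
If $x$ is feasible, then $\frac32x$ dominates a convex combination of $\{s,t\}$-tours. Consequently, the integrality ratio of the subtour elimination LP for the metric $s-t$ path TSP is exactly $3/2$.
\end{theorem}

By the separation theorem, it suffices to find for each $c\in\mathbb{R}^E_{\geq0}$ a tour of cost at most $\frac32c(x)$. Fix $x$ and $c$. Add two vertices $s',t'\notin V$, and add to $E$ just the two edges $s's$ and $tt'$, with $x$-value $1$ and cost $0$. We look for an $\{s',t'\}$-tour. Every nonempty $K\subseteq V$ now satisfies
\[d(K):=\tfrac12x(\delta(K))-1\ge0.\]
A \emph{shore} is a vertex set $R$ containing $s'$ but not $t'$. Put $z(R):=2-x(\delta(R))\le1$, and call $R$ \emph{narrow} if $z(R)>0$. For disjoint nonempty $K,K'\subseteq V$, counting edges gives
\begin{equation}\label{eq:pair}
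x(K,K')=1+d(K)+d(K')-d(K\cup K').
\end{equation}
Likewise, for shores $R\subsetneq R'$, $K=R'\setminus R$ and $p(R,R'):=x(\delta(R)\cap\delta(R'))$,
\begin{equation}\label{eq:between}
d(K)=1-\frac{z(R)+z(R')}2-p(R,R'),\qquad x(K,R)=1+d(K)+\frac{z(R')-z(R)}2 .
\end{equation}
The narrow shores form a chain~\cite{AKS}, because incomparable shores satisfy $x(\delta(R))+x(\delta(R'))\ge x(\delta(R\setminus R'))+x(\delta(R'\setminus R))\ge4$.

\begin{lemma}\label{lem:cover}
There are a vector $v$ with $0\le v\le2x$ and narrow shores $\{s'\}=V_0\subsetneq\dots\subsetneq V_m=V\cup\{s'\}$ such that, with $C_j:=\delta(V_j)$ and $z_j:=z(V_j)$,
\begin{itemize}
\item[(i)] $v(\delta(R))\ge z(R)$ for every shore $R$, and $v(C_j)=z_j$ for all $j$;
\item[(ii)] $v_e=0$ if $e$ lies in no $C_j$, and $v_e=2x_e$ if $e$ lies in at least two of them.
\end{itemize}
\end{lemma}
\begin{proof}
Let $v$ minimize $v(E)$ subject to $0\le v\le 2x$ and $v(\delta(R))\ge z(R)$ for all narrow $R$; the vector $2x$ satisfies these constraints. The dual maximizes $\sum_Rz(R)y_R-2\sum_ex_e\mu_e$ over $y,\mu\ge0$ with $\sum_{R:e\in\delta(R)}y_R-\mu_e\le1$ for all $e$. The narrow cuts containing a given edge are consecutive, so the matrix is totally unimodular, and there is an integral dual optimum. It has $y\le1$: otherwise we could decrease some $y_R$, and $\mu_e$ for all $e\in\delta(R)$, by one, and gain $2x(\delta(R))-z(R)>0$. Take the shores with $y_R=1$. Complementary slackness gives (i) and (ii). The edge $s's$ has positive $v$-value and lies in only one narrow cut, so $\{s'\}$ is among these shores, and similarly so is $V\cup\{s'\}$.
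\end{proof}

Put $w:=x-v/2\ge0$. The \emph{slabs}, ordered from left to right, are $W_0:=\{s'\}$, the \emph{proper} slabs $W_j:=V_j\setminus V_{j-1}$ $(1\le j\le m)$, and $W_{m+1}:=\{t'\}$. An edge is \emph{long} if it lies in at least two of the cuts $C_j$, and \emph{short} otherwise. For a proper slab let $\zb_j:=(z_{j-1}+z_j)/2$, and let $p_j:=p(V_{j-1},V_j)$ be the weight of the edges passing over it. Lemma~\ref{lem:cover} and \eqref{eq:between} give
\begin{equation}\label{eq:facts}
\begin{gathered}
2p_j\le\min\{z_{j-1},z_j\},\qquad 3p_j\le\zb_j+p_j=1-d(W_j)\le1,\\
w(C_j)=2-\tfrac32z_j,\qquad \tfrac14v(\delta(W_j))=\tfrac12\zb_j-p_j .
\end{gathered}
\end{equation}

Suppose that some slabs, among them $W_0$ and $W_{m+1}$, have been declared \emph{sources}. Build a forest $F$ by scanning the short edges in order of nondecreasing cost, and accepting an edge unless it creates a circuit or a path between two different sources. Proper slabs are cliques, and the short edges form a connected graph. So each tree of $F$ contains one whole source and meets no other.

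For a \emph{threshold} $r\ge0$, let $X=X_r$ be the set of short edges of cost at most $r$. A \emph{component} always means the vertex set of a connected component of the spanning subgraph with edge set $X$. The slabs that a component meets are consecutive, and form its \emph{span}. A \emph{piece} of $W_j$ is the vertex set of a connected component of the subgraph that $X$ induces on $W_j$. By the greedy rule:
\begin{itemize}
\item[(F1)] A tree of $F\cap X$ that meets no source is a component. Each piece of a source lies in a single tree of $F\cap X$.
\end{itemize}
Relate two sources if some component meets both, and call the classes of the transitive closure \emph{groups}. A group consists of consecutive sources. Its vertices are those of the trees of $F$ that contain its sources. They are connected in $F\cup X$, and by (F1) they include every component that meets one of these sources. An edge \emph{jumps} the group $\Gamma$ if it joins a vertex of an earlier group to a vertex of a later one. Let $\rho(\Gamma)$ be the $x$-weight of these edges. Since $F$ has only short edges:
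\begin{itemize}
\item[(F2)] An edge that jumps $\Gamma$ passes over all sources of $\Gamma$, and has no endpoint in a component that meets one of them. In particular it is long, and $\rho(\Gamma)\le\frac13$.
\end{itemize}

\begin{theorem}\label{thm:main}
The sources can be chosen at random so that, for every threshold $r\geq 0$,
\[\Ex\Big[\,|F\setminus X_r|+3\sum_\Gamma\rho(\Gamma)\Big]\le w(E\setminus X_r).\]
\end{theorem}

Theorem~\ref{thm:tours} follows from this. Let $T$ be the symmetric difference of $\{s',t'\}$ and the set of vertices of odd degree in $F$. Let $\operatorname{jump}_r(e)$ be the number of groups that $e$ jumps at threshold $r$, and put $c'_e:=c_e+2\int_0^\infty\operatorname{jump}_r(e)\,dr$. By a theorem of Edmonds and Johnson~\cite{EJ}, a nonnegative vector with value at least one on every cut dominates a convex combination of $T$-joins, that is, of edge sets whose set of odd vertices is $T$. The vector $(x+v)/2$ qualifies, and equals $\frac32x$ on long edges. So there is a $T$-join $J$ with
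\[c'(J)\le\tfrac12c(x+v)+3\int_0^\infty\sum_\Gamma\rho(\Gamma)\,dr .\]

Let $L$ be a cheapest set of short edges that makes $F\cup J$ connected. By Kruskal's algorithm, $c(L)=\int_0^\infty(\kappa_r-1)\,dr$, where $\kappa_r$ is the number of connected components of $F\cup J\cup X_r$. A proper initial sequence of groups defines a shore that no edge of $F$ leaves. This shore meets $T$ in an odd number of vertices, so an edge of $J$ leaves it. Hence $F\cup J\cup X_r$ would become connected if each group jumped by an edge of $J$ were attached to that edge. This shows $\kappa_r-1\le\sum_{e\in J}\operatorname{jump}_r(e)$, and thus $c(J)+2c(L)\le c'(J)$.

Now $F$, $J$ and two copies of $L$ form an $\{s',t'\}$-tour. Since $c(F)=\int_0^\infty|F\setminus X_r|\,dr$ and $w$ vanishes on long edges, integrating Theorem~\ref{thm:main} bounds the expected cost of this tour by $\frac12c(x+v)+c(w)=\frac32c(x)$.

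\section{Choosing the Sources}\label{sec:sources}

The next lemma selects the sources within one layer. It is a variant, with two types of points, of choosing one colour class of a three-coloured triangulated polygon.

\begin{lemma}\label{lem:process}
Let points on a line be \emph{big} $(\beta_j=1)$ or \emph{small} $(\beta_j=0)$. Starting from the two outermost points, which are big, insert the others one by one in a given order. There are $0/1$ variables $\xi_j$ on six equally likely outcomes, with $\Ex\,\xi_j=(1+\beta_j)/3$, such that the following hold at each stage, for the points present at that stage.
\begin{itemize}
\item[(i)] For neighbours $i,j$ we have $\Pr(\xi_i=\xi_j=1)=(\beta_i+\beta_j)/6$.
\item[(ii)] For $i<k$, all variables in $[i,k]$ equal $1$ with probability at most $(\beta_i+\beta_k)/6$, and at least one equals $1$ with probability at least $\frac23+(\beta_i+\beta_k)/6$.
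\item[(iii)] The point inserted last has value $1$ whenever both of its neighbours have value $0$.
\end{itemize}
\end{lemma}
\begin{proof}
Call $1$ the rare value of a small point, and $0$ that of a big point. We maintain three properties: each point takes its rare value with probability $\frac13$; neighbours differ with probability $\frac23$; and no constant sequence of consecutive variables contains two rare values. For the first two points use $01$, $10$ and $11$ equally often.

The first two properties give (i). The first bound in (ii) follows from the third property if $i$ and $k$ are both small. Otherwise apply (i) to a pair of neighbours in $[i,k]$, chosen with different types if $\beta_i\ne\beta_k$. The three properties are invariant under exchanging $0$ with $1$ and small with big, and this gives the second bound.

Now insert a small point $j$. Put $\xi_j=1$ when both neighbours are $0$. For each big neighbour $i$, also put $\xi_j=1$ on one outcome in which $\xi_i=1$, the other neighbour is $0$, and the sequence of ones ending at $i$ contains no small point. Such an outcome exists. Indeed, by (i), the first two conditions hold with probability at least $\frac13$, while the sequence reaches the nearest small point with probability at most $\frac16$. Put $\xi_j=0$ on all other outcomes. The three properties are preserved, and $\xi_j$ differs from its neighbours whenever they agree. A big point is inserted symmetrically.
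\end{proof}

For a proper slab, whose index we omit when it is clear, let $z^+$ and $z^-$ be the larger and the smaller of $z_{j-1},z_j$. Define
\[\alpha:=\min\{\zb,\tfrac13\},\qquad
q:=\begin{cases}0&\text{if }z^+\le\frac23\text{ or }z^-<\frac13,\\
\frac13&\text{if }z^+>\frac23\text{ and }\zb\ge\frac23,\\
(z^+-\frac23)/(2-3z^-)&\text{otherwise,}\end{cases}\]
and put $a:=\alpha+q$ and $h:=\alpha+q/2$. In the last case, $q<\frac13$ and $2\zb-1-q=(1-3q)(z^--\frac13)$. Thus
\begin{equation}\label{eq:q}
q>0\quad\text{implies}\quad \alpha=\tfrac13,\quad z^-\ge\tfrac13,\quad q\le\min\{\tfrac13,\,2\zb-1\}.
\end{equation}
In particular, $a\le\zb$ always holds.

A proper slab is \emph{full} at a threshold if it lies in one component and each of its two cuts contains an edge of $X$. Every proper slab becomes full at some threshold, and then stays full. The slabs $W_0$ and $W_{m+1}$ are never full.

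Draw $\sigma,\tau\in[0,1)$ uniformly and independently; the pair $(\sigma,\tau)$ is the \emph{layer}. A proper slab is \emph{active} if $\sigma<3\alpha$. An active slab is big if $\tau<3q$, and small otherwise. The slabs $W_0$ and $W_{m+1}$ are always active and big. Apply Lemma~\ref{lem:process} to the active slabs, inserting first those that become full last. The sources are $W_0$, $W_{m+1}$ and the active slabs with $\xi_j=1$.

A proper slab is then a source with probability $a$. Moreover, at every threshold, the active slabs that are not full form a stage of Lemma~\ref{lem:process}.

\section{Paying for a Threshold}\label{sec:threshold}

It remains to prove Theorem~\ref{thm:main}. Fix a threshold. We divide the weight of each edge outside $X$ equally between its endpoints, and draw up a balance for each slab. Deficits arise only where a component ends, and we then show how each of them is paid.

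A component that lies in one slab is a single piece, called \emph{isolated}. Any other component $U$ has a span $W_i,\dots,W_k$ with $i<k$. Its \emph{left end} is $U\cap W_i$ and its \emph{right end} is $U\cap W_k$; neither of these two slabs is full. The pieces in the ends are \emph{end pieces}, and the other pieces in $U$ are \emph{through pieces}. For a proper slab, let $o$, $n$ and $\ell$ count its isolated, end and through pieces. A cut $C_j$ is \emph{free} if it contains no edge of $X$. Let $\lambda\in\{0,1,2\}$ count the cuts of the slab that are not free. The slab is \emph{hard} if it is not full, $q>0$ and $n+2\ell\ne\lambda$. A hard slab has $n+\ell\ge2$.

The \emph{surplus} of an end piece $K$ in a proper slab is
\[u(K):=d(K)+\tfrac12\big(1-w(\delta(K)\cap X)\big)=\tfrac12w(\delta(K)\setminus X)+\tfrac14v(\delta(K))-\tfrac12 .\]
The surplus $u(A)$ of an end $A$ is the sum over its pieces. An end is \emph{negative} if its slab is proper and not hard, and $u(A)<0$. Everything we say about left ends applies symmetrically to right ends.

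For a negative left end $A=U\cap W_i$ we keep the following notation. As above, $W_k$ is the last slab of the span of $U$. Let $W_b$ be the first slab after $W_i$ that is not full, and put
\[R:=V_i\setminus A,\qquad M:=W_{i+1}\cup\dots\cup W_{b-1},\qquad \eta:=\tfrac23-z_i,\qquad\gamma:=z(R)-\tfrac23\le\tfrac13 .\]
Then $M\subseteq U$ and $b\le k$. Call $A$ \emph{plain} if $M=\emptyset$. Call it \emph{critical} if $M\ne\emptyset$ and
\[\tilde u(A):=u(A)+\tfrac12w(C_i\setminus X)<0 .\]
For a critical end put $\pi:=p(R,V_{b-1})\le p_{i+1}\le\frac13$. A critical end is \emph{special} if $A=W_i$ and $q_i=\frac13$, and \emph{ordinary} otherwise.

\begin{lemma}\label{lem:ends}
A negative left end $A$ is a single piece, and is the only negative left end in $W_i$. It satisfies $\eta>0$, $u(A)\ge-\frac34\eta$ and $u(A)\ge-\frac14(1-z_i)$. If $A$ is critical, then $W_i$ has no through piece and no other left end, $\tilde u(A)\ge\frac14\eta-\frac12\gamma$, $\gamma>0$, and $\alpha_i=\frac13$.
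\end{lemma}
\begin{proof}
By \eqref{eq:facts}, any $e\geq1$ pieces of left ends in $W_i$ have total surplus at least
\begin{equation}\label{eq:surplus}
\tfrac12\big(e-w(C_i)\big)=\tfrac12(e-1)+\tfrac34\big(z_i-\tfrac23\big).
\end{equation}
This is positive for $e\ge2$, and equals $-\frac34\eta$ for $e=1$. Also $u(A)\ge\frac12(x(A,R)-1)$, which is at least $-\frac14(1-z_i)$ by \eqref{eq:between}.

Let $A$ be critical. All edges of $X\cap C_i$ enter the full slab $W_{i+1}$, so they all start in $A$. Hence there is no through piece and no other left end, and $P:=\delta(R)\cap C_i$ is disjoint from $X$. From $x(A,R)=2-z(R)-x(P)$ and $w(P)\ge x(P)-\frac12z_i$ we get
\[\tilde u(A)\ge\tfrac12(1-z(R))-\tfrac14z_i=\tfrac14\eta-\tfrac12\gamma .\]
So $\gamma>0$. Finally, Lemma~\ref{lem:cover} gives $\frac23<v(\delta(R))\le z_{i-1}+z_i$.
\end{proof}

Put $\hat p:=\pi\le p$ for a slab that is a special end, and $\hat p:=p$ for the other proper slabs. The \emph{balance} of a proper slab that is not full is
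\[f:=\tfrac12\sum_{\text{pieces }K}w(\delta(K)\setminus X)-a(o+n+\ell-1)-(1-a)o-(\tfrac12-h)n-3\hat p\,(a-\tfrac12\lambda q).\]
Some ends also receive \emph{bonuses}:
\begin{itemize}
\item[(B1)] A plain end whose edges in $X$ enter at least two pieces of $W_b$ receives the probability that $W_b$ is a source and $W_i$ is not. If two ends qualify at the same slab $W_b$, only one of them, with the larger bonus, receives it.
\item[(B2)] An ordinary end receives $\frac16(1-3\pi)$ times the probability that $W_i$ is small, $W_{i+1}$ is active, and, in case $b<k$, also $W_b$ is active.
\item[(B3)] An ordinary end with $b<k$ receives $\frac14\pi\Pr(W_i\text{ small},\,W_b\text{ big})$.
\item[(B4)] A special end with $b<k$ receives $\frac12\pi\Pr(W_b\text{ active})$.
\end{itemize}

\begin{lemma}\label{lem:balance}
The right side of the inequality in Theorem~\ref{thm:main}, minus its left side, is at least
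\begin{equation}\label{eq:total}
\sum_{W_j\text{ proper, not full}}f_j\ +\sum_{W_j\text{ full}}\tfrac12\big(w(C_{j-1}\setminus X)+w(C_j\setminus X)\big)\ +\ \text{all bonuses}.
\end{equation}
\end{lemma}
\begin{proof}
We have $w(E\setminus X)\ge\frac12\sum_Kw(\delta(K)\setminus X)$, summing over the pieces of proper slabs. The number $|F\setminus X|$ is the number of trees of $F\cap X$ minus the number of sources. By (F1), it is at most the sum of $o+n+\ell-1$ over the proper sources, plus the number of components that meet no source. In the event of (B1), no edge of $X$ at $A$ can be rejected for joining two sources. Two pieces of $W_b$ then lie in the same tree, and the bound drops by one.

If a full slab has $e\ge2$ pieces, then the edges between them weigh at least $e-2+\zb+p\ge a(e-1)$, by \eqref{eq:facts}. So a full slab pays for its own pieces, and keeps its term in \eqref{eq:total}. An isolated piece meets no source with probability $1-a$. It remains to show that the expected number of other components meeting no source, plus $3\,\Ex\sum_\Gamma\rho(\Gamma)$, is at most
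\begin{equation}\label{eq:goal}
\sum_{W_j\text{ proper, not full}}\Big((\tfrac12-h_j)n_j+3\hat p_j(a_j-\tfrac12\lambda_jq_j)\Big)-\text{the bonuses (B2)--(B4)}.
\end{equation}

Fix the layer. Let $N$ be the set of active slabs that are not full, and put $\hat p_0=\hat p_{m+1}=0$. A group is of the \emph{first kind} if it has a source in $N$, and of the \emph{second kind} otherwise.

\smallskip\noindent\emph{Groups of the first kind.} Two consecutive members of $N$ are \emph{joined} if a component meets both. A \emph{run} is a maximal sequence of members with $\xi=1$, each joined to the next. For $\theta\ge0$, it is a \emph{$\theta$-run} if all its members have $\hat p>\theta$. By (F2), a group of the first kind with $\rho(\Gamma)>\theta$ contains a $\theta$-run.

Take a maximal joined sequence $I$ of members with $\hat p>\theta$. To count the runs contained in $I$, start with $\sum_{j\in I}\xi_j$ and subtract $\xi_j\xi_{j'}$ for each joined pair that meets $I$. If $I$ is joined to further members on both sides, add the product of the variables of $I$ and of these two members. By Lemma~\ref{lem:process}(i) and (ii), the expectation is at most $\sum_{j\in I}(\Ex\,\xi_j-\beta_j\lambda'_j/6)$, where $\lambda_j'$ counts the members joined to $W_j$. Integrating over $\theta$, we find that the groups of the first kind contribute at most
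\begin{equation}\label{eq:first}
\sum_{\text{proper }W_j\in N}3\hat p_j\big(\Ex\,\xi_j-\tfrac16\beta_j\lambda_j\big),
\end{equation}
plus a correction of at most $\frac16$ for each side of a big slab on which the cut is not free, but the slab is not joined. Assign this correction to the end, on that side, of some component crossing the cut. The slab of that end is not in $N$, and the big slab is the member of $N$ in the span that is nearest to it.

\smallskip\noindent\emph{Components.} Let $U$ be a component that is not isolated. Give each of its two ends a \emph{quota}. The quota is $\frac13+\frac16\beta_j$ if the slab $W_j$ of the end is in $N$. Otherwise it is $\frac16$ if the span contains members of $N$ and the nearest one is big, and $0$ in the remaining cases. Let $H$ be the sum of the two quotas, and let $P_0$ be the probability that a member of $N$ in the span has $\xi=1$. Then $P_0\ge H$. This follows from Lemma~\ref{lem:process}(ii) if the span contains at least two members of $N$, and from the value of $\Ex\,\xi_j$ if it contains only one.

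The sources of a group of the second kind are full, so they lie in a single component. Let $\Phi$ be the probability that $U$ meets a source, minus the expected value of $3\rho(\Gamma)$ for such a group in $U$ (taken as zero when there is none). Since $3\rho\le1$, we have $\Phi\ge P_0\ge H$. Thus $1-\Phi$ and the corrections together cost at most $\frac12-(\frac13+\frac16\beta_j)$ for each end in a member $W_j$ of $N$, and $\frac12$ for each other end. Averaged over the layers, this is $\frac12-h_j$ for an end in a proper slab, and zero for $\{s'\}$ and $\{t'\}$. Together with the average of \eqref{eq:first}, this gives \eqref{eq:goal} without the bonuses. We now find these in the fixed layer.

\smallskip\noindent\emph{Bonus (B2).} Suppose its event holds. If $W_b\in N$, then the first slab of $M$ to be inserted has neighbours $W_i$ and $W_b$. By Lemma~\ref{lem:process}(iii), $M$ contains a source whenever the event defining $P_0$ fails. The group of this source has $\rho\le\pi$, by (F2). Hence
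\begin{equation}\label{eq:third}
\Phi\ge P_0+(1-P_0)(1-3\pi).
\end{equation}
Now $1-H$ is at least $\frac16$ times the number of ends of $U$ in small slabs. So $\Phi-H$ covers (B2); if both ends qualify, use \eqref{eq:third} with the smaller $\pi$. If $W_b\notin N$, then $b=k$, the other end is not critical, and $P_0=H=\frac13$. In this case $\Pr(\xi_i=0,\xi_{i+1}=1)\ge\frac13$ gives $\Phi-H\ge\frac13(1-3\pi)$.

\smallskip\noindent\emph{Bonus (B3).} If its event holds, then $P_0\ge H+\frac16$. To see this, apply Lemma~\ref{lem:process}(ii) to $W_b,W_k$ if $W_k$ is big, and to $W_i,W_b$ otherwise. This covers the bonuses (B2) and (B3) of one end, because $\frac16(1-3\pi)+\frac14\pi\le\frac16$. Suppose that both ends are ordinary and lie in small slabs, with values $\pi$ and $\pi'$. Then $H=\frac23$, and the extra $\frac16$ covers both bonuses (B3). If an end qualifies for (B2), then \eqref{eq:third} yields that bonus in addition. If both do, it yields
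\[\Phi-H\ge\tfrac16+\tfrac16(1-3\min\{\pi,\pi'\})\ge\tfrac13-\tfrac14(\pi+\pi'),\]
which covers all four bonuses.

\smallskip\noindent\emph{Bonus (B4).} Here $W_i$ is big and $W_b\in N$. If $W_b$ is the last member of $N$ in the span, then the other end is not critical, and Lemma~\ref{lem:process}(ii) gives $P_0\ge H+\frac13$, which suffices. Otherwise let $W_{b'}$ be the next member. By Lemma~\ref{lem:process}(i), the event $(\xi_i,\xi_b,\xi_{b'})=(1,0,1)$ has probability at least
\[\Pr(\xi_b=0,\,\xi_{b'}=1)-\Pr(\xi_i=\xi_b=0)=\tfrac16(1+\beta_{b'}).\]
In this event $W_i$ alone is a run, since $C_{i-1}$ is free, and its group also contains the run of $W_{b'}$. For $\theta<\pi$ we may therefore omit the run $W_i$ from the count, which saves at least $\frac12\pi$ in \eqref{eq:first}. The run of $W_{b'}$ could be omitted by the same rule only if $W_{b'}$ is the special right end of $U$, with value $\pi'$. In that case the event has probability at least $\frac13$, and we omit just one $\theta$-run for each $\theta<\max\{\pi,\pi'\}$. This saves at least $\frac12(\pi+\pi')$.
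\end{proof}

Next we estimate the balances. Let $u_j$ be the total surplus of the ends in $W_j$. Let $\Delta_j$ be the sum of $d(K)$ over the through pieces, and in a hard slab also over the end pieces.

\begin{lemma}\label{lem:slab}
Let $W_j$ be proper and not full.
\begin{itemize}
\item[(a)] If it is not hard and $\ell=0$, then $f\ge u_j+\alpha-\frac12\zb+\frac12(2-\lambda)q(1-3p)$.
\item[(b)] If it is not hard and $\ell\ge1$, then $f\geq u_j+\frac12\Delta_j+\omega$. Here $\omega=\frac23$ if $\ell\ge3$; $\omega=\frac12-\alpha$ if $\ell=2$ and both through pieces lie in the same component; and $\omega=0$ otherwise.
\item[(c)] If it is hard, then $f\geq\frac12\Delta_j+\omega$. Here $\omega=\frac16(1-3q)$ if $(\ell,n)=(2,0)$; $\omega=0$ if $(\ell,n)=(1,1)$; and $\omega=\frac16$ otherwise.
\end{itemize}
\end{lemma}
We call $\omega$ the \emph{reserve} of the slab.
\begin{proof}
Write $W=W_j$. Replacing $\hat p$ by $p$ does not increase $f$. By \eqref{eq:pair} and \eqref{eq:facts},
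\begin{equation}\label{eq:inside}
x(K,W\setminus K)\ge\zb+p+d(K)\qquad(\emptyset\ne K\subsetneq W).
\end{equation}
Moreover, every family $\mathcal K$ of pieces of $W$ satisfies
\begin{equation}\label{eq:family}
\tfrac12\sum_{K\in\mathcal K}w(\delta(K)\setminus X)-\tfrac14\sum_{K\notin\mathcal K}v(\delta(K))\ \ge\ |\mathcal K|-2+\zb+p+\sum_{K\in\mathcal K}d(K)+\tfrac12w(\delta(W)\setminus X).
\end{equation}
Indeed, let $Y$ consist of the edges of $\delta(W)$ at pieces outside $\mathcal K$. The edges inside $W$ contribute $\sum_{\mathcal K}(1+d(K))-(2-\zb-p)+\frac12x(Y)$ to the left side. The edges of $\delta(W)$ contribute $\frac12w(\delta(W)\setminus(X\cup Y))-\frac14v(Y)$.

If $W$ is not hard, then $q=0$ or $n+2\ell=\lambda$. Substitute the second expression for $u(K)$ into $f$, and use $3\alpha\le1$ and $d(K)\ge0$ for isolated pieces. With $\mathcal K$ the family of through pieces, this gives
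\[f\ge u_j+\tfrac12\sum_{K\in\mathcal K}w(\delta(K)\setminus X)-\tfrac14\sum_{K\notin\mathcal K}v(\delta(K))+\alpha(1-\ell)-p+\tfrac12(2-\lambda)q(1-3p).\]
The term subtracted for $v$ is at most $\frac12\zb-p$. This proves (a), and, with \eqref{eq:inside}, the case $\ell=1$ of (b). For $\ell\ge2$, \eqref{eq:family} gives $f\ge u_j+\Delta_j+(\ell-2)(1-\alpha)+\zb-\alpha$. Finally, suppose that the only through pieces $K,K'$ lie in one component. Then $K\cup K'\ne W$, as $W$ is not full. So \eqref{eq:inside} and \eqref{eq:pair} give
\[x(K,W\setminus K)+x(K',W\setminus K')\ge\zb+p+d(K\cup K')+x(K,K')=\zb+p+1+\Delta_j,\]
which completes (b).

If $W$ is hard, apply \eqref{eq:family} to the end and through pieces. As $\alpha=\frac13$ and $\lambda\ge1$, we get
\[f-\Delta_j\ge(n+\ell-2)(1-a)+\zb-a-(\tfrac16-\tfrac12q)n+\psi .\]
Here $\psi=0$ if $\lambda=2$. If $\lambda=1$, then $\psi=1-\frac34z^*-\frac12p>0$, where $z^*$ is the $z$-value of the free cut. Now use \eqref{eq:q}. For $n+\ell\ge3$, the right side is at least $\frac12(1-q)+\zb-\frac23\ge\frac16$. For $(\ell,n)=(2,0)$ it is $\zb-\frac13-q\ge\frac16(1-3q)$, and for $(1,1)$ it is $\zb-\frac12-\frac12q\ge0$. For $(0,2)$ we have $\lambda=1$. If $z^{**}$ is the $z$-value of the other cut, then $p\le z^{**}/2$, and the right side is at least $\frac13-\frac14z^*+\frac14z^{**}\ge\frac16$.
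\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{thm:main}]
We show that \eqref{eq:total} is nonnegative. Set aside the amounts $\frac12\Delta_j$ and the reserves. Give each negative left end with $M\ne\emptyset$ the amount $\frac12w(C_i\setminus X)$ from the term of the full slab $W_{i+1}$, so that its surplus becomes $\tilde u(A)$; do the same for right ends. Outside hard slabs, only plain and critical ends still have negative surplus.

For a critical end put
\[D:=\tfrac32\gamma+3\pi-1,\qquad\eta':=\tfrac23-z_{b-1},\qquad
\nu:=\begin{cases}1-3\alpha_b&\text{if }b<k,\\0&\text{if }b=k.\end{cases}\]
We have
\begin{equation}\label{eq:D}
d(A\cup M)=\tfrac12\eta'-\tfrac13D\ge0,\qquad \nu\le\max\{0,\tfrac32\eta'\},\qquad D\le\pi .
\end{equation}
The first relation is \eqref{eq:between}, and the second follows from $\zb_b\ge\frac12z_{b-1}$. For the third, $z_{b-1}\ge2\pi$ gives $D\le\frac32\eta'\le1-3\pi$; add twice the inequality $D\le3\pi-\frac12$.

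\begin{claim}\label{cl:debts}
What is left of each balance becomes nonnegative once the ends in its slab are paid the following \emph{debts}: $-u(A)$ for a plain end, $\max\{0,\frac12D\}$ for a special end, and $\frac14(1-3q_i)\min\{\gamma,z_i\}$ for an ordinary end. This does not use the positive surplus of any end whose edges of $X$ leave through a cut with $z_j<\frac23$.
\end{claim}

Only case (a) of Lemma~\ref{lem:slab} needs an argument. First suppose that the slab has no critical end. If $\zb\le\frac23$, then $\alpha\ge\frac12\zb$. Otherwise $q=\frac13$, and we must find $\frac12\zb-\frac13$. A free cut supplies $\frac16(1-3p)$, which suffices as $p\le1-\zb$. If neither cut is free, the ends at the cut with value $z^+$ supply $\frac34(z^+-\frac23)$ by \eqref{eq:surplus}, which also suffices.

For a special end, the definition of $f$ gives $f\ge\frac12w(C_{i-1})-\frac32\pi=-\frac12D$.

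Now let $A$ be an ordinary left end, so $\alpha=\frac13$. Split the bound in (a) into one term for each cut $C_j$ of the slab. This term is $\frac16-\frac14z_j$, plus $\frac12q(1-3p)$ if the cut is free, plus the surplus of the ends attached to it. Put $\gamma':=\min\{\gamma,2\eta\}$. By Lemma~\ref{lem:ends}, the term of $C_i$ is at least $\frac12(\eta-\gamma')\ge-\frac14\gamma'$. Note that this term is positive if $\eta>\frac13$, and that $z_i\ge\gamma$ if $\eta\le\frac13$. If $z_{i-1}\le\frac23$, then $q=0$, and each of the two terms is settled separately by the stated debts.

So let $\varepsilon:=z_{i-1}-\frac23>0$, and denote the term of $C_{i-1}$ by $\zeta$. If this cut is free, then $\zeta=\frac12q(1-3p)-\frac14\varepsilon$. Otherwise $\zeta\ge\frac12\varepsilon$, by \eqref{eq:surplus}. If $\eta>\frac13$, then $q=0$, and the two terms sum to at least
\[\tfrac12(\eta-\gamma)-\tfrac1{12}\ge-\tfrac14\min\{\gamma,z_i\}.\]
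If $\eta\le\frac13$, then $3q\eta\le\varepsilon\le3q(\varepsilon+\eta)$, and it is enough to have $\zeta\ge\frac34q\gamma'$. When $C_{i-1}$ is not free, this follows from $\gamma'\le2\eta$. When $C_{i-1}$ is free and $A\ne W_i$, Lemma~\ref{lem:cover} and \eqref{eq:between} give
\[z(R)\le v(\delta(R))\le2p(V_{i-1},R)+z_i-2p\le2-z_{i-1}-z(R)+z_i-2p .\]
This says $1-3p\ge\frac32(\varepsilon+\eta+2\gamma)$, so $\zeta\ge\frac32q\gamma$. In the remaining case, $A=W_i$, we argue directly. As $A$ is not special, $\gamma=\varepsilon=3q\eta<\eta$, so the term of $C_i$ is positive. Also $2p\le z_i$ gives $1-3p\ge\frac32\eta$, and hence $\zeta\ge0$. Claim~\ref{cl:debts} is proved.

\begin{claim}\label{cl:reduce}
After (B2) is used, the debt of an ordinary end is at most $\frac1{12}$, and at most $\frac16(1-3q_i)\max\{0,D+\nu\}$.
\end{claim}

The first bound holds as $\gamma\le\frac13$. The bonus equals $\frac16(1-3q_i)(1-3\pi)\min\{3\alpha_{i+1},1-\nu\}$. If the minimum is $1-\nu$, use $\frac32\gamma-(1-3\pi)(1-\nu)\le D+\nu$. Otherwise $1>3\alpha_{i+1}\ge\frac32z_i+3\pi$, because $z_{i+1}\ge2\pi$. Then $3\alpha_{i+1}(1-3\pi)\ge\frac32z_i$, and the whole debt is paid. Claim~\ref{cl:reduce} is proved.

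\medskip
It remains to pay the debts that are still positive. By \eqref{eq:D}, a critical end with such a debt has $\eta'>0$, and owes at most $\frac16$. A plain end owes at most $\frac14$, and by \eqref{eq:q} at most $\frac16$ if $q_i>0$ or $q_b>0$. In all cases $z_{b-1}<\frac23$, so $W_b$ is proper. We send the debt to $W_b$. By Lemma~\ref{lem:ends}, a slab receives at most one debt from each side. Put $B:=U\cap W_b$.

\smallskip\noindent\emph{Case 1: $b=k$ and $W_b$ is not hard.} We use the surplus of the right end $B$.

Let $A$ be plain. If $B$ is one piece, then $u(A)+u(B)\ge1+d(A)+d(B)-x(A,B)\ge0$ by \eqref{eq:pair}. Otherwise $u(A)+u(B)\ge\frac32+d(A)-x(A,B)$. This is nonnegative as well, since $x(A,B)\le2+2d(A)-x(A,R)\le\frac32+d(A)$ by \eqref{eq:between}.

Let $A$ be critical. Then $\nu=0$, so $D>0$ and the debt is at most $\frac12D$. If $B$ has several pieces, then $u(B)\ge\frac34z_{b-1}\ge\frac12D$, by \eqref{eq:surplus} and $z_{b-1}\ge2\pi$. If $B$ is one piece, then \eqref{eq:pair} and \eqref{eq:D} give
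\begin{align*}
u(B)+\tfrac12w(C_{b-1}\setminus X)&\ge d(B)+\tfrac12+\tfrac12w(C_{b-1})-x(A\cup M,B)\\
&\ge\tfrac34\eta'-d(A\cup M)=\tfrac14\eta'+\tfrac13D\ \ge\ \tfrac12D .
\end{align*}
The second summand on the left comes from the full slab $W_{b-1}$, and is either untouched or already part of the surplus of $B$. So $B$ has no debt, and Claim~\ref{cl:debts} did not use the amount we need.

\smallskip\noindent\emph{Case 2: Case 1 does not apply, and the edges of $X$ from $A\cup M$ to $W_b$ enter a single piece $K$.} Put $e:=x(A\cup M,K)-1-d(A\cup M)$, so that $e\le d(K)$ by \eqref{eq:pair}. We take $\frac12\max\{0,e\}$ from the summand $\frac12d(K)$ of $\frac12\Delta_b$. This summand suffices even if $K$ is also charged from the right, with value $e'$. For then $K\ne W_b$, and \eqref{eq:inside} gives
\[e+e'\le x(\delta(K))-x(K,W_b\setminus K)-2\le d(K).\]
A plain end has $u(A)\ge-\frac12e$, so it is paid. A critical end also takes the amount $\frac12w(C_{b-1}\setminus X)$ of the full slab $W_{b-1}$. This is untouched, since $B$ is not a negative end. By \eqref{eq:D}, the end gets at least
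\[\tfrac12\big(w(C_{b-1})-1-d(A\cup M)\big)=\tfrac12\eta'+\tfrac16D\ge\max\{\tfrac12D,\ \tfrac16(D+\nu)\}.\]

\smallskip\noindent\emph{Case 3: Case 1 does not apply, and these edges enter at least two pieces.} We use the reserve of $W_b$ and the bonuses (B1), (B3) and (B4). By Lemma~\ref{lem:process}(i), the bonus (B1) is at least $a_b-\frac12(3q_i\alpha_b+q_b)\ge\frac12a_b$. Since $D\le\pi$, a special end with $b<k$ owes at most $\frac12\pi\nu\le\frac16\nu$ after (B4).

Suppose that $W_b$ is not hard. Then $b<k$, so $\ell_b\ge2$ and $q_b=0$. If $\ell_b\ge3$, the reserve $\frac23$ pays two debts. Otherwise the reserve is $\frac12-\alpha_b=\frac16+\frac13(1-3\alpha_b)$, which pays for two critical ends. If one of the ends to be paid here is plain, and its own slab has $q=0$, then the reserve and (B1) amount to at least $\frac12$, which pays any two debts. If there are plain ends, but all their slabs have $q>0$, then each debt is at most $\frac16$. The reserve and (B1) then amount to at least $\frac12-\frac12\alpha_b\ge\frac13$.

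Suppose that $W_b$ is hard. Then $\nu=0$. One of its cuts has $z$-value above $\frac23$, so it receives only one debt, and this is at most $\frac16$. The reserve pays it unless $(\ell_b,n_b)=(2,0)$; the pair $(1,1)$ cannot occur, because $B$ has at least two pieces. So assume $(\ell_b,n_b)=(2,0)$, and hence $b<k$. A plain end is paid by (B1), as $\frac12a_b\ge\frac16$. A special end is paid by (B4). An ordinary end owes at most $\frac16\pi\Pr(W_i\text{ small})$. This is covered by (B3) together with the reserve, which equals $\frac16\Pr(W_b\text{ small})$.

\smallskip
All debts are paid, so \eqref{eq:total} is nonnegative.
\end{proof}

For rational $x$ and $c$, the proof is a deterministic polynomial algorithm. The slabs come from one linear program with an interval matrix. There are only $O(|V|^2)$ different layers, and each has six outcomes. For each outcome we build $F$ greedily, compute a minimum $c'$-cost $T$-join, and reconnect with doubled edges. The cheapest of these $O(|V|^2)$ tours costs at most $\frac32c(x)$.

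\end{document}
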